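\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\T{{\mathbb T}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-symmetric gravity waves on deep water]{Non-symmetric gravity waves on deep water, with and without Stokes corners}
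\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that irrotational water of infinite depth carries periodic traveling gravity waves with no axis of symmetry. The waves have three crests per period, at three different heights. We obtain uncountably many with real-analytic profile, and infinitely many of extreme form, in which one of the three crests is a corner of $120^\circ$. The proof rounds off the corners of Stokes' highest wave at unequal scales and shows that, with three crests, the matching conditions decouple.
\end{abstract}

\maketitle

\section{Introduction}

Consider an ideal fluid of infinite depth which moves in a vertical plane under gravity, with no vorticity and no surface tension. A wave of permanent form traveling at speed $c>0$ is a steady flow in the frame that moves with it. In that frame, with the gravitational constant set to $1$, the Euler equations reduce to a Bernoulli problem for the stream function $\psi$ and the profile $Y$:
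\begin{equation}\label{eq:pde}
\begin{cases}
\Delta\psi=0 & \text{in } \{y<Y(x)\},\\
\psi=0,\quad |\nabla\psi|^2=-2y & \text{on } \{y=Y(x)\},\\
\nabla\psi\to(0,-c) & \text{as } y\to-\infty.
\end{cases}
\end{equation}
By a \emph{periodic wave} we mean a solution which is periodic in $x$, with $Y$ Lipschitz and non-constant and $\psi$ of class $C^1$ up to the boundary. Its \emph{crests} are the local maxima of $Y$. It is \emph{extreme} if $Y$ reaches the stagnation level $y=0$, and \emph{symmetric} if some translate of $Y$ is even. Two waves are \emph{equivalent} if they are related by horizontal translation, reflection and the scaling $Y\mapsto\lambda^{-1}Y(\lambda\,\cdot)$.

The existence theory for \eqref{eq:pde} concerns symmetric waves. Keady and Norbury \cite{KN} constructed Stokes waves, which have one crest per period, at large amplitude. Toland \cite{T78} and McLeod \cite{McL} obtained an extreme wave as their limit. Amick, Fraenkel and Toland \cite{AFT} and Plotnikov \cite{P82} proved that its crests are corners of $120^\circ$, and Plotnikov and Toland \cite{PT} constructed an extreme wave which is convex between its corners. Buffoni, Dancer and Toland \cite{BDT} proved that waves of longer period bifurcate from the Stokes waves, as Chen and Saffman \cite{CS} had observed numerically. These waves are symmetric too. For waves with one crest per period, symmetry is forced under monotonicity hypotheses by results going back to Garabedian \cite{G}.

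In 1987 Zufiria \cite{Z} computed non-symmetric solutions of \eqref{eq:pde} with six crests per period; see also \cite{SS}. As recalled in \cite{WYZ}, the problem of proving that non-symmetric periodic waves exist was posed by Okamoto \cite{O} and by Constantin \cite{C}. Varvaruca \cite{V} lists the existence of non-symmetric \emph{extreme} waves as an open problem. The expectation that they exist motivated the proof of the Stokes conjecture without symmetry assumptions by Varvaruca and Weiss \cite{VW}. More recently, Kriventsov and Weiss \cite{KW} gave a min-max construction of waves of finite depth which does not impose symmetry, and pointed to the same numerical evidence. Their method does not decide whether the waves it produces are symmetric.

\begin{question}\label{q}
Is there a periodic wave which is not symmetric? Can such a wave be extreme?
\end{question}

Two existence results for related problems come closest. M{\ae}hlen and Svensson Seth \cite{MS} found non-symmetric solutions of the capillary-gravity Whitham equation. Wang, Yan and Zhou \cite{WYZ} constructed non-symmetric water waves of finite depth by placing concentrated vortices in the fluid. These constructions use a resonance due to surface tension, or the freedom to choose the vorticity. Neither is available in \eqref{eq:pde}, and neither construction gives extreme waves.

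We answer both parts of Question \ref{q} in the affirmative.

\begin{theorem}\label{main1}
There are uncountably many pairwise inequivalent periodic waves which are not symmetric. For each of them $Y$ is negative and real analytic, and a minimal period contains exactly three crests, at three different heights.
\end{theorem}

To describe the extreme waves, let $\mu=0.714\ldots$ be the positive root of
\begin{equation}\label{eq:mu}
\mu\tanh(\pi\mu/2)=1/\sqrt3 .
\end{equation}
We fix the scaling by requiring that the product of the speed and the minimal period be $6\pi$.

\begin{theorem}\label{main2}
There are infinitely many pairwise inequivalent extreme periodic waves which are not symmetric. More precisely, there is $\delta_0>0$ such that the following holds with $\delta_n=\delta_0e^{-n\pi/\mu}$. For all integers $k\ge1$ and $n\ge n_0(k)$ there is a periodic wave with exactly three crests in a minimal period, at the heights
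\[
0,\qquad -\bigl(\tfrac12+o(1)\bigr)\delta_n^{2/3},\qquad -\bigl(\tfrac12+o(1)\bigr)\delta_{n+k}^{2/3}\qquad(n\to\infty).
\]
The first crest is a corner of $120^\circ$, and the profile is real analytic elsewhere. As $n\to\infty$, the profiles converge locally uniformly to that of the convex extreme wave of \cite{PT}.
\end{theorem}

Thus Stokes' highest wave is not isolated among extreme waves once its period is tripled. All of our waves are close to it. We do not know whether they are connected to the six-crested waves of \cite{Z}, or whether a min-max method can reach them.

The proof views the convex extreme wave as a wave with three corners per period, and replaces the $j$-th corner by a rounded crest of size $\nu_j$. The model for a rounded crest is the inner solution of Longuet-Higgins and Fox \cite{LF1}, who matched it formally to the extreme wave in the case of equal crests \cite{LF2}. McLeod \cite{McL} studied this boundary layer rigorously. Far from its center the inner solution differs from the corner flow by an oscillating term, whose complex amplitude $z_j=A\nu_j^{1-i\mu}$ runs along a logarithmic spiral.

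The linearized problem at the extreme wave imposes two real conditions on $(z_0,z_1,z_2)$. Since that wave is not explicit, we cannot compute them. With three crests, however, translations and reflections generate all permutations of the $z_j$, and this forces the conditions to be
\[
\Im(e^{-i\gamma}z_0)=\Im(e^{-i\gamma}z_1)=\Im(e^{-i\gamma}z_2)
\]
for some angle $\gamma$. Whatever $\gamma$ is, some line of that direction crosses the spiral in three distinct points. These give three crests of different heights, which rules out symmetry.

Three difficulties have to be overcome. First, the coefficient $A$ must not vanish. Second, the linearized problem must have no solution which changes the spacing of the corners without rounding any of them. We exclude such solutions by explicit inequalities drawn from convexity, which can be checked by hand. Third, to reach extreme waves the estimates must be uniform as one $\nu_j$ tends to zero with the others fixed. They come from a multiplier identity which is related to the monotonicity formula of Frank, Lenzmann and Silvestre \cite{FLS} for fractional Schr\"odinger operators.

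Section \ref{s:prelim} introduces the conformal formulation and the known results we use. Section \ref{s:blocks} describes the corner and the rounded crest, and Section \ref{s:linear} treats the linearization at the extreme wave. We glue in Section \ref{s:glue} and solve the matching conditions in Section \ref{s:exist}. Section \ref{s:shape} determines the shape of the surface and proves the theorems.

\section{Preliminaries}\label{s:prelim}

Let $\zeta=\xi+i\eta$ range over the lower half-plane, and set
\[
\T=\R/6\pi\Z,\qquad \xi_j=2\pi j\quad(j\in\Z/3\Z),\qquad d(\xi)=\dist(\xi,2\pi\Z),\qquad S=\sin(\xi/2).
\]
We regard $6\pi$-periodic holomorphic functions as functions of $w=e^{-i\zeta/3}$ in the unit disc, and write $\cH^p$ for the Hardy spaces, viewed as real vector spaces. The mean of $f$ over $\T$ is $\la f\ra$; for $f\in\cH^1$ it is the value at $w=0$. We often use Smirnov's maximum principle: the quotient of a Hardy function by an outer function lies in $\cH^p$ if its boundary values lie in $L^p$. The conjugation operator $\cC$ has symbol $i\operatorname{sgn}$, so that $\Im f=\cC\Re f+\la\Im f\ra$.

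For $\alpha\in\CC$ with $|\alpha|<1$, let
\[
P_\alpha=\frac{1-|\alpha|^2}{|w-\alpha|^2}=1+p_\alpha+O(|\alpha|^2),\qquad p_\alpha=2\Re(\alpha e^{i\xi/3}).
\]
We will solve
\begin{equation}\label{eq:main}
u'=3P_\alpha\sin\theta\quad\text{on }\T,\qquad f=\log u+3i\theta\in\cH^2 .
\end{equation}
We always write $W=e^{f/3}=qe^{i\theta}$, so that $u=q^3$. For $\alpha=0$, \eqref{eq:main} is Nekrasov's equation without symmetry. The parameter $\alpha$ accounts for an automorphism of the disc, which lets us keep the three crests at the points $\xi_j$.

\begin{lemma}[Conformal formulation]\label{lem:conformal}
Let $f$ solve \eqref{eq:main} with $u$ Lipschitz, $u\gtrsim d$ and $\sup|\theta|<\pi/2$. Then there is a solution of \eqref{eq:pde} of period $6\pi/c$ whose surface is parametrized from left to right by $\xi$, with height $-q^2/2$ and slope $-\tan\theta$. The surface is real analytic where $u>0$.
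\end{lemma}

\begin{proof}
The form $P_\alpha\,d\xi$ is the pull-back of $d\xi$ under an automorphism of the disc, so we may assume $\alpha=0$. We have $W^{\pm1}\in\cH^2$ and $(q^2/2)'=q^{-1}\sin\theta=-\Im(1/W)$. Integration over $\T$ shows that $c=\la W\ra$ is real, and it is positive since $|\theta|<\pi/2$. Let $Z$ be a primitive of $1/W$ with $\Im Z=-q^2/2$ on $\R$. As $\Re Z'>0$, $Z$ maps the half-plane conformally onto the region below a graph of slope $-\tan\theta$. Now $\psi\circ Z=-\eta$ defines a solution, because $|\nabla\psi|=|W|$. Analyticity follows from Remark \ref{r:reg} and Lewy's theorem \cite{L}.
\end{proof}

\begin{remark}[Local regularity]\label{r:reg}
Let $f$ be holomorphic in a half-disc, with $\Im f$ bounded and with $\Re f$ of class $C^{m,1/2}$ on the diameter. By Privalov's theorem and reflection, these two bounds control the $C^{m,1/2}$ norm of $f$ on a smaller half-disc. If on the diameter $(\Re f)'$ is a smooth function of $\xi$ and $f$, iteration bounds all derivatives of $f$.
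\end{remark}

The residual of \eqref{eq:main} always satisfies one linear relation.

\begin{lemma}[Residual identity]\label{lem:identity}
For any $f=\log u+3i\theta\in\cH^2\cap W^{1,2}(\T)$, with $c=\exp\la P_\alpha\log q\ra$,
\[
\int_\T(u'-3P_\alpha\sin\theta)\Bigl(\frac qc-\frac cq\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
The terms containing $u'$ are exact derivatives. With $\beta=\la P_\alpha\theta\ra$, Poisson's formula gives $\la P_\alpha W^{\pm1}\ra=(ce^{i\beta})^{\pm1}$. Hence $\la P_\alpha(q/c)^{\pm1}\sin\theta\ra=\sin\beta$ for both signs.
\end{proof}

Suppose that $\alpha=0$, that $f$ is $2\pi$-periodic, $u$ is even and $\theta$ is odd. In the variable $\sigma=2\tan(\xi/2)$, \eqref{eq:main} then reads $u_\sigma=3\sin\theta/(1+\sigma^2/4)$ together with
\begin{equation}\label{eq:nek}
\theta(\sigma)=\frac1{3\pi}\int_0^\infty\log\Bigl|\frac{\sigma+r}{\sigma-r}\Bigr|\,\frac{u_\sigma(r)}{u(r)}\,dr .
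\end{equation}
The logarithm is at least $2\min(\sigma/r,r/\sigma)$. We take three facts from the literature.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite{KN,A}; see also \cite{T96}.)} For every small $\nu>0$ there is a smooth solution of this symmetric type with $u(0)=\nu$ and $0<\theta<\pi/3$ for $0<\xi<\pi$.
\item \textup{(\cite{AFT}.)} If $\theta$ satisfies \eqref{eq:nek} on $(0,\infty)$ with $u(\sigma)=3\int_0^\sigma\sin\theta$, and $0<\inf\theta\le\sup\theta\le\pi/3$, then $\theta\equiv\pi/6$.
\item \textup{(\cite{PT}.)} There is a solution $f_*=\log u_*+3i\theta_*$ of this symmetric type with $u_*(0)=0$, such that $\theta_*$ decreases on $0<\xi\le\pi$ from $\theta_*(0+)=\pi/6$ to $\theta_*(\pi)=0$.
\end{enumerate}
\end{proposition}

We fix $f_*$ from now on. By \eqref{eq:nek}, $\theta_*\gtrsim1/\sigma$ for $\sigma\ge1$. Thus $\theta_*>0$ on $(0,\pi)$ and $\theta_*'(\pi)<0$.

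For $\nu\in[0,1]^3$ define the weight $\rho=\min_j(|\xi-\xi_j|+\nu_j)$, with distances taken on $\T$.

\begin{lemma}[Conjugate functions]\label{lem:conj}
Let $h=a+ib\in\cH^2$.
\begin{enumerate}
\item If $\int|h|^2/d<\infty$, then $\int_\T\cot(\xi/2)\,ab=3\pi(\la a\ra^2-\la b\ra^2)$.
\item For $m=1,2$ we have $\int\rho^m b'^2\lesssim\int(\rho^ma'^2+\rho^{m-2}a^2)$, uniformly in $\nu$. Derivatives are taken on $\{\rho>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\cot(\zeta/2)h^2=i\frac{1+w^3}{1-w^3}h^2$ lies in $\cH^1$, so its mean is $i\la h\ra^2$. Taking imaginary parts gives (1).

For (2), cover $\{\rho>0\}$ by intervals $I$ whose doubles $2I$ have bounded overlap and satisfy $\rho\asymp|I|$ on $2I$. Let $\chi$ be a cutoff supported in $2I$ and equal to $1$ on $\frac32I$. Then $\|\cC(\chi a)'\|_{L^2}\lesssim\|a'\|_{L^2(2I)}+\|a/\rho\|_{L^2(2I)}$. At $\xi\in I$ the derivative of $\cC((1-\chi)a)$ is at most $C\int|a(r)|(\rho(\xi)+\rho(r))^{-2}dr$. Finally, the kernel
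\[
\frac{\rho(\xi)^{m/2}\rho(r)^{1-m/2}}{(\rho(\xi)+\rho(r))^2}\le\frac1{d(\xi)+d(r)}
\]
defines a bounded operator on $L^2$, by Hilbert's inequality.
\end{proof}

\section{The corner and the rounded crest}\label{s:blocks}

\subsection{Asymptotics}

The Stokes corner flow is the solution $f=\log(3i\zeta/2)$ of $u'=3\sin\theta$ on $\R$. Its linearization is $(|\xi|a)'=\cC a/\sqrt3$. The even and odd extensions of $\xi^{s-1}$ lead to the symbols
\[
m_e(s)=s+\frac{\cot(\pi s/2)}{\sqrt3},\qquad m_o(s)=s-\frac{\tan(\pi s/2)}{\sqrt3}.
\]

\begin{lemma}[Exponents]\label{lem:zeros}
In $|\Re s|\le5/3$ the only zeros of $m_e$ are $\pm i\mu$, and they are simple. In $1/2\le\Re s\le1$ the function $m_o$ has no zeros.
\end{lemma}

\begin{proof}
By their partial fraction expansions, $s^{-1}\cot(\pi s/2)$ and $s^{-1}\tan(\pi s/2)$ are real only when $s^2$ is real. So all zeros are real or imaginary. The odd function $m_e$ is positive on $(0,1]$, and $m_e(s)\ge s-1>0$ on $(1,5/3]$. For $t>0$, the function $-im_e(it)=t-\coth(\pi t/2)/\sqrt3$ has positive derivative and vanishes at $\mu$. Lastly, $s^{-1}\tan(\pi s/2)$ increases on $(0,1)$ and equals $\sqrt3$ at $s=1/3$.
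\end{proof}

In particular, for $z\in\CC$ the function
\[
\Phi_z(\sigma)=z(i\sigma)^{-1+i\mu}+\bar z(i\sigma)^{-1-i\mu},
\]
which is holomorphic in the lower half-plane, satisfies $(|\sigma|\Re\Phi_z)'=\Im\Phi_z/\sqrt3$ on $\R\setminus\{0\}$. Its real part is even and its imaginary part is odd.

Put $t=\log\sigma$, $V=\log\frac{2u}{3\sigma}$ and $B=3\theta-\pi/2$. Then \eqref{eq:nek} becomes $B=\kappa*V_t$, where
\[
\kappa(t)=\frac1\pi\log|\coth(t/2)|,\qquad\int_\R\kappa(t)e^{-\lambda t}dt=\frac{\tan(\pi\lambda/2)}\lambda\quad(|\Re\lambda|<1).
\]

\begin{lemma}[Rates of convergence]\label{lem:rates}
Let $V$ be Lipschitz on $\R$. Set $B=\kappa*V_t$, $Q=V_t+V-B/\sqrt3$ and $D=|V|+|B|$.
\begin{enumerate}
\item If $D\to0$ as $t\to-\infty$ and $|Q|\lesssim D^2+e^{2t}$ for $t\le0$, then $D\lesssim e^{2t/3}$.
\item If $D\to0$ as $t\to\infty$ and $|Q|\lesssim D^2$ for $t\ge0$, then there is $A\in\CC$ such that, as $t\to\infty$,
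\[
V+iB=\Phi_A(e^t)+O(e^{-7t/4}),\qquad V_t=\partial_t\Re\Phi_A(e^t)+O(e^{-7t/4}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $1/m_e(1+\lambda)$ and $\tan(\pi\lambda/2)/m_e(1+\lambda)$ are holomorphic in a strip slightly wider than $-2\le\Re\lambda\le2/3$, except for simple poles at $-1\pm i\mu$. They are $O(1/|\lambda|)$ at infinity in that strip. Let $G_1,G_2$ be their inverse two-sided Laplace transforms along $\Re\lambda=0$, and let $G=|G_1|+|G_2|$. Plancherel's theorem on neighboring lines gives $e^{-\lambda t}G\in L^1$ for $-1<\lambda\le2/3$. Since $V$ and $Q$ grow at most linearly, $V=G_1*Q$ and $B=G_2*Q$.

Take $\lambda=2/3$ in case (1) and $\lambda=-7/8$ in case (2). Given $\delta>0$, there is a half-line $I$ on which $D$ is bounded and such that $|Q|\le\delta D1_I+C_\delta e^{\lambda t}$ on $\R$. Hence $D1_I\le\delta G*(D1_I)+C_\delta'e^{\lambda t}$. If $\delta$ is small, iteration gives $D\lesssim e^{\lambda t}$. This proves (1).

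In case (2) we now have $|Q|\lesssim e^{-7t/4}$ on $\R$, and $e^tQ\in L^1$. Move the contour defining $G_1,G_2$ to $\Re\lambda=-7/4$. The new kernels contribute $O(e^{-7t/4})$. The residues contribute $2\Re(Ce^{\lambda_0t})$ to $V$ and $2\Re(C\tan(\pi\lambda_0/2)e^{\lambda_0t})$ to $B$, where $\lambda_0=-1+i\mu$ and $C\in\CC$. This is the first expansion, with $A=C/\cos(\pi\lambda_0/2)$. The second follows from $V_t=Q-V+B/\sqrt3$.
\end{proof}

The next lemma is a weak form of the expansion of Amick and Fraenkel \cite{AF}.

\begin{lemma}[The corner]\label{lem:corner}
The function $f_*-\log(3i\zeta/2)$ and its derivatives of order $m\le2$ are $O(|\zeta|^{2/3-m})$ as $\zeta\to0$ in the closed half-plane.
\end{lemma}

\begin{proof}
For $f_*$ we have $e^V(1+V_t)=2\sin(\pi/6+B/3)/(1+e^{2t}/4)$, and $V,B\to0$ as $t\to-\infty$. Lemma \ref{lem:rates}(1) gives the case $m=0$ on the real axis, and the maximum principle extends it to the half-plane. For $\xi>0$ the difference $K=f_*-\log(3i\zeta/2)$ satisfies
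\begin{equation}\label{eq:autonomous}
\xi\Re K'=2e^{-\Re K}\sin(\pi/6+\Im K/3)-1,
\end{equation}
and the right side vanishes at $K=0$. The bounds on derivatives follow from Cauchy's estimates and Remark \ref{r:reg} on rescaled half-discs.
\end{proof}

\begin{lemma}[The rounded crest]\label{lem:inner}
There are smooth functions $U,\Theta$ on $\R$, even and odd respectively, with the following properties.
\begin{enumerate}
\item $U'=3\sin\Theta$, $U(0)=1$ and $U\asymp1+|\sigma|$.
\item For $\sigma>0$ we have $\min(\sigma,1)\lesssim\Theta\le\pi/3$ and $(U\cos\Theta)'\ge0$.
\item $H=\log U+3i\Theta-\log(3i\sigma/2)$ lies in the Hardy space $\cH^2$ of the lower half-plane. There is $A\in\CC$ such that, for real $\sigma\to\pm\infty$,
\[
H=\Phi_A+O(|\sigma|^{-7/4}),\qquad\Re H'=\Re\Phi_A'+O(|\sigma|^{-11/4}),\qquad H'=O(\sigma^{-2}).
\]
\item $A\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
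As in \cite{McL}, we blow up the waves of Proposition \ref{prop:known}(1). For these waves the pressure $-\Im Z-|W|^2/2$ is superharmonic, zero on $\R$ and positive at large depth. Its $\eta$-derivative on $\R$ is therefore non-positive, which is the classical inequality $u\theta_\xi\le\cos\theta$. So $(u\cos\theta)_\xi=\sin\theta\,(3\cos\theta-u\theta_\xi)\ge0$ for $0<\xi<\pi$.

In the variable $\sigma$, set $U_\nu(\sigma)=u(\nu\sigma)/\nu$ and $\Theta_\nu(\sigma)=\theta(\nu\sigma)$. They satisfy \eqref{eq:nek} and $U_\nu'=3\sin\Theta_\nu/(1+\nu^2\sigma^2/4)$. For $0<r\le1/\nu$ let $l=\int_r^{2r}U_\nu'/U_\nu>0$. By \eqref{eq:nek}, $\Theta_\nu\gtrsim l$ on $[r,2r]$. Hence $l\gtrsim lr/U_\nu(2r)$, that is, $U_\nu(2r)\gtrsim r$. It follows that $0\le U_\nu'/U_\nu\lesssim1/(1+\sigma)$ on all of $(0,\infty)$. Along a subsequence $U_\nu$ converges locally uniformly, and then $\Theta_\nu$ converges pointwise by \eqref{eq:nek}. The limits satisfy (1) and \eqref{eq:nek}, $\Theta\le\pi/3$, and $U\cos\Theta$ is non-decreasing for $\sigma>0$. For a large constant $C$ we have $U(C\sigma)\ge2U(\sigma)$ whenever $\sigma\ge1$, so \eqref{eq:nek} gives the lower bound in (2).

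The same compactness argument applies to $U(r\sigma)/r$ and $\Theta(r\sigma)$ as $r\to\infty$. By Proposition \ref{prop:known}(2), $\Theta\to\pi/6$ and $U/\sigma\to3/2$ at $+\infty$. Since $H=V+iB$ satisfies \eqref{eq:autonomous}, Lemma \ref{lem:rates}(2) gives the first two expansions in (3). In particular $\Re H\in L^2(\R)$, and \eqref{eq:nek} says that $\Im H=\cC\Re H$. Smoothness and the bound on $H'$ follow from Remark \ref{r:reg}.

To prove (4), suppose that $A=0$. Then $H=O(|\sigma|^{-7/4})$ at infinity in the whole half-plane. Let $W_0=(3i\sigma/2)^{1/3}$ and $W=W_0e^{H/3}$, so that $W=qe^{i\Theta}$ on $\R$ with $q^3=U$. By integrating the remainders from infinity we obtain primitives $Z$ of $1/W$ and $\tilde Z$ of $W$ with
\[
Z=\frac{3\sigma}{2W_0}\bigl(1+O(|\sigma|^{-7/4})\bigr),\qquad\tilde Z=\frac{3\sigma W_0}4\bigl(1+O(|\sigma|^{-7/4})\bigr).
\]
By symmetry both are imaginary on the imaginary axis. On $\R$ we have $\Im Z=-q^2/2$ and $\Im\tilde Z=q^4/4$. Indeed, the derivatives agree because $q^2q'=\sin\Theta$, and the differences tend to $0$ at infinity. Therefore
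\[
\Pi=ZW-2\tilde Z/W
\]
is holomorphic, is $O(|\sigma|^{-3/4})$, is imaginary on the imaginary axis, and has $\Pi(0)=-i$.

On $\R$ the function $p=(q^2\bar Z-2\tilde Z)/q$ is real, and $p(0)=0$. Differentiation gives $(qp)'=2q^{-1}\sin\Theta\Re Z-q\cos\Theta=2q^{-2}\Im(ZW)$. Hence
\[
\Pi=qp/W+2i\Im(ZW)=pe^{-i\Theta}+iq^2(qp)'=p\cos\Theta+iUp'.
\]
Rotating the contour to the negative imaginary axis, and then integrating by parts with $Up^2\to0$, we find
\[
0<\int_0^\infty|\Pi(-ir)|^2dr=\Im\int_0^\infty\Pi^2\,d\sigma=\int_0^\infty U\cos\Theta\,(p^2)'=-\int_0^\infty(U\cos\Theta)'p^2\le0 .
\]
This is a contradiction.
\end{proof}

\subsection{Explicit bounds for the extreme wave}

\begin{lemma}[Consequences of convexity]\label{lem:bounds}
On $(0,\pi)$ we have
\[
3\xi\sin\theta_*\le u_*\le\tfrac32\xi,\qquad1.3\,S\le u_*\le3 .
\]
Moreover $I_*:=\int_0^\pi\sin\xi\tan\theta_*\,d\xi>0.27$.
\end{lemma}

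\begin{proof}
We drop the stars. As $u$ is concave with $0\le u'\le3/2$, the first pair of inequalities holds, and $u'/u$ is positive, decreasing and at most $1/\xi$. Write $f=l_0-\sum_{n\ge1}l_ne^{-in\zeta}$, so that $3\theta=\sum l_n\sin n\xi$. With $\Si(x)=\int_0^xt^{-1}\sin t\,dt$, an alternating series estimate gives
\[
0<nl_n=\frac2\pi\int_0^\pi\frac{u'}u\sin n\xi\le\frac2\pi\Si(\pi),\qquad\Si(\pi)<1.86 .
\]
Thus $u(\pi)\le3\int_0^\pi\theta=\sum_{n\text{ odd}}2l_n/n\le\frac\pi2\Si(\pi)<3$.

The coefficient of $e^{-i\zeta}$ in the bounded holomorphic function $(1-e^{-2i\zeta})e^{-f}$ is
\[
l_1e^{-l_0}=\frac2\pi\int_0^\pi\frac{\sin3\theta}u\sin\xi\le\frac2\pi\int_0^\pi\frac{3\sin\theta}u\sin\xi=l_1 .
\]
So $l_0\ge0$. Let $\bar\xi=\pi/2+1/3$ be the midpoint of $[2/3,\pi]$. Since $\log u$ is concave,
\[
0\le\int_0^\pi\log u\le\int_0^{2/3}\log\frac{3\xi}2\,d\xi+\Bigl(\pi-\frac23\Bigr)\log u(\bar\xi)=-\frac23+\Bigl(\pi-\frac23\Bigr)\log u(\bar\xi).
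\]
This gives $u(\bar\xi)>e^{0.269}>1.3>2\bar\xi/3$. By concavity and monotonicity, $u\ge\min(2\xi/3,\,1.3)\ge1.3\,S$.

For $0<y\le1.3$ the inverse function of $u$ therefore satisfies $2y/3\le\xi(y)\le3y/2\le\pi-2y/3$. Using $\Si(x)\ge x-x^3/18$, we conclude that
\[
3I_*\ge3\int_0^\pi\theta\sin\xi=\int_0^\pi\frac{u'}u\sin\xi\ge\int_0^{1.3}\frac{\sin(2y/3)}y\,dy=\Si\Bigl(\frac{13}{15}\Bigr)>0.83 .\qedhere
\]
\end{proof}

\section{The linearization at the extreme wave}\label{s:linear}

In this section $u,\theta,q,W$ refer to $f_*$, and derivatives on $\T$ are taken away from the points $\xi_j$. For $h=a+ib$ let
\[
L_*h=(ua)'-b\cos\theta .
\]
We use the spaces
\[
\cD=\{h\in\cH^2:\ d\,h'\in L^2\},\qquad\cD_0=\Bigl\{h\in\cD:\ \int\bigl(d\,a'^2+|h|^2/d\bigr)<\infty\Bigr\},
\]
with $\|h\|_\cD=\|h\|_{L^2}+\|d\,h'\|_{L^2}$, and set $\cR=L_*\cD\subset L^2(\T)$. If $h\in\cD$, then $d|h|^2$ has an integrable derivative and $|h|^2$ is integrable, so $h=o(d^{-1/2})$. By the maximum principle, $h=O(|\zeta-\xi_j|^{-1/2})$ near $\xi_j$ in the half-plane. Similarly, if $h\in\cD_0$ then $a\to0$ at each $\xi_j$.

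\subsection{Regular solutions}

The first lemma is an instance of Kondrat'ev's method for conical points \cite{K}.

\begin{lemma}[Closed range and regularity]\label{lem:closed}
The space $\cR$ is closed in $L^2$. If $h\in\cD$ and $\int(L_*h)^2/d<\infty$, then $h\in\cD_0$.
\end{lemma}

\begin{proof}
On $\R$ let $Ma=\frac32\bigl((|\xi|a)'-\cC a/\sqrt3\bigr)$, acting on functions with $a,\xi a'\in L^2$. Under the Mellin transform, $M$ multiplies the even and odd parts by $\frac32m_e$ and $\frac32m_o$ on the line $\Re s=1/2$. By Lemma \ref{lem:zeros}, $1/m_e$ and $1/m_o$ are holomorphic and $O(1/|s|)$ on $1/2\le\Re s\le1$. Hence
\begin{equation}\label{eq:mellin}
\|a\|_{L^2}+\|\xi a'\|_{L^2}\lesssim\|Ma\|_{L^2}.
\end{equation}
The line $\Re s=1$ corresponds to $L^2(d\xi/|\xi|)$. So by the Paley--Wiener theorem for a strip, if $Ma$ also lies in this space, then so do $a$ and $\xi a'$.

Let $h\in\cD$, and let $\chi\ge0$ be an even cutoff supported in $(-\delta,\delta)$ and equal to $1$ near $0$. By Lemma \ref{lem:corner},
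\begin{equation}\label{eq:local}
M(\chi a)=\chi L_*h+\chi\,O\bigl(|\xi|^{2/3}(|h|+|\xi a'|)\bigr)+\tfrac32|\xi|\chi'a+\tfrac{\sqrt3}2\bigl(\chi b-\cC(\chi a)\bigr).
\end{equation}
The last term is given by an integral operator whose kernel is smooth and is $O(1/|\xi|)$ at infinity. So the last two terms define compact operators from $\cD$ to $L^2(\R)$. Away from the points $\xi_j$, the difference $ua'-L_*h$ is also compact. By Lemma \ref{lem:conj}(2), $\|h\|_\cD\lesssim\|a\|_{L^2}+\|d\,a'\|_{L^2}+|\la b\ra|$. We apply \eqref{eq:mellin} at each $\xi_j$ and take $\delta$ small to absorb the second term of \eqref{eq:local}. This bounds $\|h\|_\cD$ by $\|L_*h\|_{L^2}$ and compact terms, so $\cR$ is closed.

If $\int(L_*h)^2/d<\infty$, the right side of \eqref{eq:local} lies in $L^2(d\xi/|\xi|)$ up to a multiple of $\chi$. The function $M(\xi\chi)$ is Lipschitz and non-zero at $0$, so this multiple can be removed by subtracting a multiple of $\xi\chi$ from $\chi a$. Thus $a$ and $\xi a'$ lie in $L^2(d\xi/|\xi|)$ near $0$. The same then holds for $b=((ua)'-L_*h)\sec\theta$.
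\end{proof}

Define the even, $2\pi$-periodic functions
\[
v=u\sec\theta,\qquad R=\sin\xi\tan\theta,\qquad J=-u\sin\xi\,(\sec\theta)',\qquad\omega=v+3R+J .
\]
All are non-negative; for $J$ this is the convexity of the wave. We have $-u^2\bigl(\cot(\xi/2)/(u\cos\theta)\bigr)'=\omega/(2S^2)$. Integration by parts and Lemma \ref{lem:conj}(1) therefore give
\begin{equation}\label{eq:energy}
\int_\T2\cot(\xi/2)\sec\theta\;a\,L_*h=\int_\T\frac{\omega a^2}{2S^2}-6\pi\bigl(\la a\ra^2-\la b\ra^2\bigr)\qquad(h\in\cD_0).
\end{equation}

\begin{lemma}[Injectivity]\label{lem:inj}
The operator $L_*$ is injective on $\cD$.
\end{lemma}

\begin{proof}
If $L_*h=0$, then $h\in\cD_0$. Since $\omega\ge1.3|S|$, \eqref{eq:energy} gives
\[
(6\pi\la a\ra)^2\le\int_\T\frac{\omega a^2}{S^2}\int_\T\frac{S^2}\omega\le12\pi\la a\ra^2\cdot\frac{12}{1.3}.
\]
As $4/1.3<\pi$, we get $\la a\ra=0$. Then \eqref{eq:energy} gives $a=0$ and $\la b\ra=0$.
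\end{proof}

Let $\tau$ be a real trigonometric polynomial with frequencies in $\{\pm1/3,\pm2/3\}$. Since $f_*'=O(w^3)$, the function $\tau f_*'$ is holomorphic in the disc and vanishes at $w=0$. From $u''=3\theta'\cos\theta$ we get
\begin{equation}\label{eq:tau}
L_*(\tau f_*')=\tau'u'.
\end{equation}
If $\tau$ vanishes at the points $\xi_j$, then $\tau f_*'\in\cD$ by Lemma \ref{lem:corner}.

The next lemma says that, to first order, the spacing of the corners cannot change while all three stay sharp.

\begin{lemma}[Rigidity of the corners]\label{lem:rigid}
If $\alpha\ne0$, then $p_\alpha u'\notin\cR$.
\end{lemma}

\begin{proof}
Suppose otherwise. As $\cR$ is invariant under translation by $2\pi$, its complexification contains $e^{i\xi/3}u'$. The function $\tau=2Se^{-i\xi/6}=i(e^{-2i\xi/3}-e^{i\xi/3})$ vanishes at the points $\xi_j$, and $e^{i\xi/3}=\tau'+\frac{2i}3\tau$. By \eqref{eq:tau} the complexification contains $\tau'u'$, and hence $\tau u'$. By Lemma \ref{lem:closed} there are $a_1+ib_1$ and $a_2+ib_2$ in $\cD_0$ such that the complex functions $a=a_1+ia_2$ and $b=b_1+ib_2$ satisfy
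\begin{equation}\label{eq:trapped}
(ua)'-b\cos\theta=Se^{-i\xi/6}\sin\theta .
\end{equation}
After projecting, we may assume that $a$ and $b$ have frequencies in $1/3+\Z$ only. Then $b=\cC a$ and both have mean zero. Write $a=Se^{-i\xi/6}\tilde a$. Adding the two identities \eqref{eq:energy} gives
\begin{equation}\label{eq:first}
\int\omega|\tilde a|^2=2\Re\int R\tilde a .
\end{equation}
Next multiply \eqref{eq:trapped} by $2\cos(\xi/2)e^{i\xi/6}\sec\theta$ and integrate by parts. The term with $b$ is
\[
\int b\,(e^{-i\xi/3}+e^{2i\xi/3})=i\int a\,(e^{-i\xi/3}-e^{2i\xi/3})=2\int S^2\tilde a,
\]
and we obtain
\begin{equation}\label{eq:second}
\int T\tilde a=\int R,\qquad T=S^2(v-2)+J-\tfrac i6v\sin\xi .
\end{equation}
By \eqref{eq:first} and \eqref{eq:second},
\[
\int R=\Re\int(T+6R)\tilde a-3\int\omega|\tilde a|^2\le\int\frac{|T+6R|^2}{12\,\omega}.
\]
The first and last integrands are even and $2\pi$-periodic. Using $(x+J)^2/(y+J)\le x^2/y+J$ for $y>0$, we get
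\begin{equation}\label{eq:three}
12I_*\le\int_0^\pi\frac{(S^2(v-2)+6R)^2}{v+3R}+\int_0^\pi J+\frac1{36}\int_0^\pi v\sin^2\xi .
\end{equation}

We estimate the three terms. On $(0,\pi)$, Lemma \ref{lem:bounds} and $\theta\le\pi/6$ give
\[
1.3\,S\le v\le\min(2\sqrt3,\sqrt3\,\xi),\qquad3R\le\min(v,\sqrt3\sin\xi).
\]
We claim that the first integrand is at most $6R+\frac34S^2$. The difference, multiplied by $v+3R$, equals
\[
S^2\Bigl[\tfrac34v-S^2(v-2)^2\Bigr]+6R\Bigl[v-3R+\tfrac38S^2-2S^2(v-2)\Bigr].
\]
Suppose $v\le2$. Then the second bracket is non-negative. So is the first, because $S^2\le v^2/1.69$ and $v(2-v)^2\le32/27<\frac34\cdot1.69$. Now suppose $2\le v\le2\sqrt3$. Then $(v-2)^2\le\frac34v$, which settles the first bracket. In the second, replace $3R$ by $\sqrt3\sin\xi$. The result is affine in $v$ and positive at $v=2$. At $v=2\sqrt3$ it is at least
\[
3.46-1.28(1-\cos\xi)-\sqrt3\sin\xi\ge2.18-\sqrt{1.28^2+3}>0 .
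\]
The claim follows, so the first term of \eqref{eq:three} is at most $6I_*+3\pi/8$.

For the second term we integrate by parts and use $\sec\theta-1=\tan\theta\tan(\theta/2)$ and $u\cot\xi\le3/2$:
\[
\int_0^\pi J=\int_0^\pi(3\sin\theta+u\cot\xi)\tan(\theta/2)\,R\le3\tan(\pi/12)\,I_*<0.81\,I_* .
\]
The third term is at most $\sqrt3\,\pi^2/144<0.12$. So \eqref{eq:three} gives $5.19\,I_*<1.3$. This contradicts $I_*>0.27$.
\end{proof}

\subsection{Singular solutions}

Let $\sigma_j=6\tan((\zeta-\xi_j)/6)$. This maps the disc conformally onto the lower half-plane and sends $\xi_j$ to $0$. For $z\in\CC^3$ set
\[
\Phi^z=\sum_j\Phi_{z_j}(\sigma_j).
\]
On $\T$ this function is Lipschitz away from the points $\xi_j$. By Lemma \ref{lem:corner} and the equation for $\Phi_{z_j}$, we have $|L_*\Phi^z|\lesssim|z|d^{-1/3}$. We may therefore define the real-linear map
\[
\Lambda:\CC^3\times\CC\to\cQ:=L^2(\T)/\cR,\qquad\Lambda(z,\alpha)=[L_*\Phi^z-p_\alpha u'].
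\]
Let $\CC^3_0=\{z:z_0+z_1+z_2=0\}$ and
\[
\cK=\{z\in\CC_0^3:\ \Lambda(z,\alpha)=0\text{ for some }\alpha\}.
\]

\begin{lemma}[Green's identity]\label{lem:green}
If $z,z'\in\cK$, then $\sum_j\Im(z_j\overline{z_j'})=0$.
\end{lemma}

\begin{proof}
We pass to a Robin problem by a transformation of the type introduced by Plotnikov \cite{P91}. Let $\Lambda(z,\alpha)=0$ with $z\in\CC^3_0$, and let $\tau$ be the primitive of $p_\alpha$ with mean zero. By \eqref{eq:tau} there is $h_1\in\cD$ such that
\[
h=a+ib=\Phi^z+h_1-\tau f_*'
\]
satisfies $L_*h=0$. The three translates of $\Phi^z-\tau f_*'$ by multiples of $2\pi$ sum to zero. By Lemma \ref{lem:inj} the same is true of $h_1$. In particular $h$ vanishes at $w=0$. Hence
\[
\Xi(\zeta)=\int_{-i\infty}^\zeta\frac hW,\qquad\Psi=W\Xi,\qquad\phi=\Im\Psi
\]
are $6\pi$-periodic, decay exponentially as $\eta\to-\infty$, and are $C^1$ up to the real axis away from the points $\xi_j$.

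Move the origin to $\xi_j$, and write $i\zeta=re^{i\beta}$ and $W_0=(3i\zeta/2)^{1/3}$. Since $-\tau f_*'/W=3(\tau/W)'-3\tau'/W$, Lemma \ref{lem:corner} gives $(\Xi-3\tau/W)'=\Phi_{z_j}(\zeta)/W_0+O(r^{-5/6})$. Therefore
\begin{equation}\label{eq:Xi}
\Xi=\frac{3\tau}W+\frac{\Psi_0}{W_0}+\text{const}+O(r^{1/6}),\qquad
\Psi_0=-i\Bigl(\frac{z_j(i\zeta)^{i\mu}}{i\mu-1/3}+\frac{\bar z_j(i\zeta)^{-i\mu}}{-i\mu-1/3}\Bigr).
\end{equation}
It follows that
\begin{equation}\label{eq:phi}
\phi=-2\cosh(\mu\beta)\Re\frac{z_jr^{i\mu}}{i\mu-1/3}+O(r^{1/3}),
\end{equation}
and the gradient of the remainder is $O(r^{-2/3})$.

On the real axis, $L_*h=0$ gives $\Im\Xi'=(b\cos\theta-a\sin\theta)/q=(q^2a)'$. So $\Im\Xi-q^2a$ is constant on each of the three arcs between the points $\xi_j$. Near $\xi_j$ the terms containing $\tau$ cancel in this difference, and by \eqref{eq:Xi} the rest is an even function plus $O(r^{1/6})$. Hence the three constants agree. They vanish because the three translates sum to zero. Thus $\Im(\Psi/W)=q^2a$, that is, $\phi\cos\theta-\Re\Psi\sin\theta=ua$. From $\Psi'=h+\Psi W'/W$ we now obtain
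\[
\phi_\eta=\Re\Psi'=a+\frac{\sin\theta}u\Re\Psi-\theta'\phi=\Bigl(\frac{\cos\theta}u-\theta'\Bigr)\phi\qquad\text{on }\eta=0 .
\]

Apply Green's formula to the harmonic functions $\phi$ belonging to $z$ and $z'$, on a period of the half-plane with half-discs of radius $r$ about the $\xi_j$ removed. Only the half-circles contribute. By \eqref{eq:phi}, their contribution tends as $r\to0$ to a fixed non-zero multiple of $\sum_j\Im(z_j\overline{z_j'})$.
\end{proof}

Translation by $2\pi$ splits the quotient as $\cQ=\cQ_0\oplus\cQ_1$. Here $\cQ_0$ consists of the invariant classes, and $\cQ_1$ of the classes whose three translates sum to zero. With $c_*=\la W\ra>0$, set
\[
\chi_*=q/c_*-c_*/q\in L^2(\T).
\]

\begin{lemma}[Obstructions]\label{lem:five}
The space $\Lambda(\CC_0^3\times\CC)\subset\cQ_1$ has dimension $6-\dim\cK\ge4$. The functional $F\mapsto\int F\chi_*$ vanishes on $\cR$ and is non-zero on $\cQ_0$. In particular $\dim\cQ\ge5$.
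\end{lemma}

\begin{proof}
By Lemma \ref{lem:rigid}, the kernel of $\Lambda$ on $\CC^3_0\times\CC$ is isomorphic to $\cK$. By Lemma \ref{lem:green}, $\cK$ is an isotropic subspace of a symplectic space of dimension $4$. So $\dim\cK\le2$.

For $h\in\cD$ we have $ua/q\to0$ at each $\xi_j$. As $u(q^{\pm1})'=\pm q^{\pm1}\sin\theta$, integration by parts gives
\[
\int q^{\pm1}L_*h=-\Im\int W^{\pm1}h=-6\pi c_*^{\pm1}\la b\ra .
\]
So $\chi_*$ annihilates $\cR$. It is non-zero and $2\pi$-periodic, so the functional does not vanish on $[\chi_*]\in\cQ_0$.
\end{proof}

Since $\cR$ is closed and $\dim\cQ\ge5$, we can fix a five-dimensional space $\cF$ of smooth functions, supported away from the points $\xi_j$, with $\cF\cap\cR=\{0\}$.

\section{Rounding the corners}\label{s:glue}

Let $\nu_0,\nu_1,\nu_2>0$ and $\alpha\in\CC$, and suppose that
\[
\e=\max_j\nu_j+|\alpha|
\]
is small. No constant or error term in this section depends on the ratios of the $\nu_j$. Set $H_j=H(\sigma_j/\nu_j)$ and $z_j=A\nu_j^{1-i\mu}$, so that $\Phi_A(\sigma_j/\nu_j)=\Phi_{z_j}(\sigma_j)$. Let $g$ be the polynomial of degree at most $2$ in $w$ with
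\[
g(\xi_j)=\log P_\alpha(\xi_j)-\sum_{l\ne j}H_l(\xi_j)\qquad(j=0,1,2).
\]
Its coefficients are $O(\e)$. Our approximate solution and its error are
\[
f_\nu=\log u_\nu+3i\theta_\nu=f_*+H_0+H_1+H_2+g,\qquad E=u_\nu'-3P_\alpha\sin\theta_\nu .
\]
The logarithmic singularities cancel. Hence $f_\nu\in\cH^2\cap W^{1,2}(\T)$, with $u_\nu(\xi_j)=P_\alpha(\xi_j)\nu_j$ and $\theta_\nu(\xi_j)=0$. We compare $f_\nu$ with the piecewise smooth function
\[
f^\sharp=\log u^\sharp+3i\theta^\sharp=
\begin{cases}
\log\nu_j+(\log U+3i\Theta)\bigl((\xi-\xi_j)/\nu_j\bigr)&\text{if }|\xi-\xi_j|<\sqrt{\nu_j},\\
f_*&\text{elsewhere.}
\end{cases}
\]
Corrections will lie in $\cX=\{h\in\cH^2\cap W^{1,2}(\T):h(\xi_j)=0\text{ for all }j\}$. We use the norms
\[
\|h\|_\cX^2=\int\bigl(\rho|h'|^2+|h|^2/\rho\bigr),\qquad\|F\|_\cY^2=\int F^2/\rho .
\]
Note that $\sup|h|^2\le2\int|h||h'|\le\|h\|_\cX^2$.

\begin{lemma}[The approximate solution]\label{lem:approx}
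For $|\xi-\xi_j|\le\pi$,
\begin{equation}\label{eq:close}
u_\nu\asymp\rho,\qquad|f_\nu-f^\sharp|\lesssim\e^{1/3},\qquad\frac{|u_\nu-u_*|}\rho+|\theta_\nu-\theta_*|\lesssim\frac{\nu_j}\rho+\e .
\end{equation}
Moreover $\|E\|_\cY\lesssim\e^{2/3}$, and $[E]=\Lambda(z,\alpha)+o(\e)$ in $\cQ$.
\end{lemma}

\begin{proof}
On this interval $\rho\asymp d+\nu_j$. Write $f_\nu=f_*+H_j+\log P_\alpha+\Gamma$. Then $\Gamma(\xi_j)=0$ and $\Gamma'=O(\e)$, by Lemma \ref{lem:inner}(3). Also
\begin{equation}\label{eq:twoforms}
f_*+H_j=\log\nu_j+(\log U+3i\Theta)(\sigma_j/\nu_j)+K,\qquad K=f_*-\log(3i\sigma_j/2).
\end{equation}
Here $|K|+d|K'|\lesssim d^{2/3}$, while $|H_j|+d|H_j'|\lesssim\nu_j/d$ for $d\ge\nu_j$. These bounds give \eqref{eq:close}.

Write $H_j=V+iB$ and $E_j=(u_*e^V)'-3\sin(\theta_*+B/3)$. Then $E=P_\alpha e^{\Re\Gamma}E_j+O(\e\rho)$. For $d\le\nu_j$, \eqref{eq:twoforms} gives
\[
E_j=e^{\Re K}\bigl(3\sigma_j'\sin\Theta+\nu_jU\Re K'\bigr)-3\sin(\Theta+\Im K/3)=O(\nu_jd^{-1/3}).
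\]
For $d\ge\nu_j$ and, say, $\xi>\xi_j$, we compare the definition of $E_j$ with the equation for $U$:
\begin{align*}
E_j&=e^Vu_*V'+3\bigl[e^V\sin\theta_*-\sin(\theta_*+B/3)\bigr],\\
0&=e^V\frac{3\sigma_j}{2\sigma_j'}V'+3\bigl[e^V\sin(\pi/6)-\sin(\pi/6+B/3)\bigr].
\end{align*}
The first terms differ by $O(d^{5/3}|V'|)$ and the brackets by $O(d^{2/3}|H_j|)$. So again $E_j=O(\nu_jd^{-1/3})$. Altogether $|E|\lesssim\e\rho+\nu_jd^{-1/3}$, which gives $\|E\|_\cY\lesssim\e^{2/3}$.

On compact sets away from the points $\xi_j$, the function $f_\nu-f_*-\Phi^z-g$ and the derivative of its real part are $O(\e^{7/4})$. So on such sets
\[
E-\bigl(L_*\Phi^z+L_*g-p_\alpha u_*'\bigr)=O(\e^{7/4}).
\]
On all of $\T$ the left side is $O(\e d^{-1/3})$. It is therefore $o(\e)$ in $L^2$. Since $L_*g\in\cR$, the last assertion follows.
\end{proof}

For $f=\log u+3i\theta=f_\nu+h$ with $h=a+ib$, we have
\begin{equation}\label{eq:expand}
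e^{-a}(u'-3P_\alpha\sin\theta)=E+L_\nu h+N(h),\qquad L_\nu h=u_\nu a'+P_\alpha(3a\sin\theta_\nu-b\cos\theta_\nu).
\end{equation}
Here $N(h)$ is the second order Taylor remainder of $-3P_\alpha e^{-a}\sin(\theta_\nu+b/3)$. It contains no derivatives, so on the unit ball of $\cX$
\begin{equation}\label{eq:N}
\|N(h_1)-N(h_2)\|_\cY\lesssim(\|h_1\|_\cX+\|h_2\|_\cX)\|h_1-h_2\|_\cX .
\end{equation}

\begin{lemma}[Uniform invertibility]\label{lem:invert}
For small $\e$, the map $(h,F)\mapsto L_\nu h-F$ is an isomorphism from $\cX\times\cF$ onto $L^2(\T)$, and
\begin{equation}\label{eq:uniform}
\|h\|_\cX+\|F\|_{L^2}\lesssim\|L_\nu h-F\|_\cY .
\end{equation}
Moreover $L^2(\T)=\cR\oplus\cF$, so that $\dim\cQ=5$.
\end{lemma}

\begin{proof}
Let $h\in\cX$ and $G=u^\sharp a'+3a\sin\theta^\sharp-b\cos\theta^\sharp$. By \eqref{eq:close}, $\|G-L_\nu h\|_\cY\lesssim\e^{1/3}\|h\|_\cX$. On each smooth piece of $f^\sharp$ we have $G=(u^\sharp a)'-b\cos\theta^\sharp$. There also $\cot(\xi/2)(u^\sharp\cos\theta^\sharp)'\ge0$, by Lemma \ref{lem:inner}(2) and the monotonicity of $u_*$ and $\theta_*$. Hence
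\[
-(u^\sharp)^2\Bigl(\frac{\cot(\xi/2)}{u^\sharp\cos\theta^\sharp}\Bigr)'\ge\frac{u^\sharp}{2S^2}\gtrsim\frac\rho{d^2}.
\]
Multiply $G$ by $2\cot(\xi/2)\,a\sec\theta^\sharp$ and integrate by parts as in \eqref{eq:energy}. The boundary terms have the form $\cot(\xi/2)u^\sharp a^2\sec\theta^\sharp$. They vanish at $\xi_j$, because $a^2=o(d)$. At $\xi_j\pm\sqrt{\nu_j}$ they cancel up to $O(\e^{1/3})\sup a^2$, by \eqref{eq:close}. Using Lemma \ref{lem:conj}(1), we obtain
\[
\int\frac{\rho a^2}{d^2}\lesssim\Bigl(\int\frac{\rho a^2}{d^2}\Bigr)^{1/2}\|G\|_\cY+\la a\ra^2+\e^{1/3}\|h\|_\cX^2 .
\]
The left side is finite by Hardy's inequality, and $\rho\ge d$. So
\begin{equation}\label{eq:aest}
\|a\|_\cY\lesssim\|G\|_\cY+|\la a\ra|+\e^{1/6}\|h\|_\cX .
\end{equation}
Next multiply $G$ by $b/u^\sharp$. Since $\cos\theta^\sharp\ge1/2$ and $\int a'b=-\int ab'$, we get
\[
\|b\|_\cY^2\lesssim(\|a\|_\cY+\|G\|_\cY)\|h\|_\cX .
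\]
The definition of $G$ and Lemma \ref{lem:conj}(2) give $\|h\|_\cX\lesssim\|G\|_\cY+\|a\|_\cY+\|b\|_\cY$. Thus $\|h\|_\cX\lesssim\|G\|_\cY+\|a\|_\cY$. With \eqref{eq:aest} this yields, for small $\e$,
\begin{equation}\label{eq:almost}
\|h\|_\cX\lesssim\|L_\nu h\|_\cY+|\la a\ra| .
\end{equation}

Consider now a sequence with $\e\to0$, along which $\|h_n\|_\cX+\|F_n\|_{L^2}$ is bounded and $L_\nu h_n-F_n\to G$ in $L^2$. Along a subsequence, $h_n\rightharpoonup h$ in $\cD$ and $F_n\to F$ in $\cF$. By \eqref{eq:close}, $L_*h-F=G$. If \eqref{eq:uniform} failed, there would be such a sequence with $\|h_n\|_\cX+\|F_n\|_{L^2}=1$ and $\|L_\nu h_n-F_n\|_\cY\to0$. Then $F\in\cF\cap\cR=\{0\}$, and $h=0$ by Lemma \ref{lem:inj}. So $\|F_n\|_\cY\to0$ and $\la a_n\ra\to0$, and \eqref{eq:almost} gives $\|h_n\|_\cX\to0$. This contradiction proves \eqref{eq:uniform}.

The map $h\mapsto u_\nu a'$ from $\cH^2\cap W^{1,2}$ to $L^2$ has the complex constants as its kernel, and its range has codimension $1$. So it has index $1$, and so does its compact perturbation $L_\nu$. As $\cX$ has codimension $6$ and $\dim\cF=5$, the map in the statement has index $0$. By \eqref{eq:uniform} it is an isomorphism.

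Finally, let $G$ be smooth and supported away from the points $\xi_j$. Solve $L_\nu h-F=G$ and let $\e\to0$. The limit argument above shows that $G\in\cR+\cF$. This space is closed, so it is all of $L^2$.
\end{proof}

\begin{lemma}[Reduction to four equations]\label{lem:reduction}
For small $\e$ there are $h\in\cX$ and $F\in\cF$, depending continuously on $(\nu,\alpha)$, such that
\[
E+L_\nu h+N(h)=F,\qquad\|h\|_\cX\lesssim\e^{2/3},\qquad[F]=\Lambda(z,\alpha)+o(\e).
\]
If the $\cQ_1$-component of $[F]$ vanishes, then $f=f_\nu+h$ solves \eqref{eq:main}.
\end{lemma}

\begin{proof}
By \eqref{eq:N} and Lemmas \ref{lem:approx} and \ref{lem:invert}, the contraction principle gives $(h,F)$ in a ball of radius $C\e^{2/3}$. For positive $\nu_j$, the coefficients of $L_\nu$ and $N$ depend continuously on $(\nu,\alpha)$ in $L^\infty$, and $E$ does so in $L^2$. Hence the fixed point is continuous. By \eqref{eq:close},
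\[
|(L_\nu-L_*)h|\lesssim(\nu_j/\rho+\e)(\rho|a'|+|h|)\qquad\text{for }|\xi-\xi_j|\le\pi .
\]
So $\|(L_\nu-L_*)h\|_{L^2}\lesssim\e^{1/2}\|h\|_\cX\lesssim\e^{7/6}$. Also $\|N(h)\|_{L^2}\lesssim\e^{4/3}$ and $L_*h\in\cR$. Thus $[F]=[E]+O(\e^{7/6})=\Lambda(z,\alpha)+o(\e)$.

By Lemmas \ref{lem:five} and \ref{lem:invert}, $\cQ_0$ is one-dimensional. It is spanned by the class of some $F_0\in\cF$ with $\int F_0\chi_*\ne0$. If the $\cQ_1$-component of $[F]$ vanishes, then $F=\lambda F_0$ for some $\lambda\in\R$. By \eqref{eq:expand} and Lemma \ref{lem:identity},
\[
\lambda\int e^aF_0\Bigl(\frac qc-\frac cq\Bigr)=0 .
\]
As $\e\to0$, we have $f\to f_*$ in $L^2$ and uniformly on the support of $F_0$. So the integral tends to $\int F_0\chi_*\neq0$, and $\lambda=0$ for small $\e$.
\end{proof}

\section{Existence of solutions with unequal crests}\label{s:exist}

We first determine $\Lambda$, up to constants that will play no role.

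\begin{lemma}[Decoupling]\label{lem:decouple}
There are $\gamma\in\R$, a real-linear map $\alpha_*:\CC^3\to\CC$ and an isomorphism $\Lambda_1:\R^2\times\CC\to\cQ_1$ such that
\[
\Lambda(z,\alpha)=\Lambda_1\Bigl(\Im\bigl(e^{-i\gamma}(z_1-z_0)\bigr),\ \Im\bigl(e^{-i\gamma}(z_2-z_0)\bigr),\ \alpha-\alpha_*(z)\Bigr).
\]
\end{lemma}

\begin{proof}
Since $\dim\cQ=5$, Lemma \ref{lem:five} shows that $\dim\cK=2$, that $\Lambda(\CC_0^3\times\CC)=\cQ_1$ has dimension $4$, and that pairing with $\chi_*$ is injective on $\cQ_0$. If $z_0=z_1=z_2$, then $L_*\Phi^z$ is $2\pi$-periodic and odd. As $\chi_*$ is even, $\Lambda(z,0)=0$ for such $z$.

Translation by $2\pi$ permutes the $z_j$ cyclically. The reflection $h(\zeta)\mapsto\overline{h(-\bar\zeta)}$ preserves $\cD$, exchanges $z_1$ and $z_2$ in $\Phi^z$, and turns $L_*h$ into $-(L_*h)(-\xi)$. The latter operation turns $p_\alpha u_*'$ into $p_{\bar\alpha}u_*'$. So $\cK$ is invariant under all permutations of the coordinates.

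A non-zero element of $\cK$ has two different coordinates. Subtracting its image under their transposition, we find that $e^{i\gamma}(1,-1,0)\in\cK$ for some $\gamma$. The permutations of this vector span $e^{i\gamma}\R^3\cap\CC_0^3$, which has dimension $2$ and therefore equals $\cK$. By Lemma \ref{lem:rigid}, $\ker\Lambda$ is the graph of a linear map $\alpha_*$ over the space of those $z$ for which $\Im(e^{-i\gamma}z_j)$ is independent of $j$. Extend $\alpha_*$ linearly to $\CC^3$. The argument of $\Lambda_1$ in the statement is then a surjective linear map with the same kernel as $\Lambda$, and the lemma follows.
\end{proof}

Since $A\ne0$, we can define $\delta_0>0$ by $\mu\log\delta_0=\arg A-\gamma$. Then
\[
\Im(e^{-i\gamma}A\nu^{1-i\mu})=-|A|\,\Upsilon(\nu),\qquad\Upsilon(\nu)=\nu\sin\bigl(\mu\log(\nu/\delta_0)\bigr).
\]
The zeros of $\Upsilon$ are the numbers $\delta_n=\delta_0e^{-n\pi/\mu}$.

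\begin{lemma}[Matching]\label{lem:match}
Let $k\ge1$ and $n\ge n_0(k)$. For every $\nu_0\in(0,\delta_{n+k}/5]$ there are
\[
\nu_1\in[\delta_n/2,2\delta_n],\qquad\nu_2\in[\delta_{n+k}/2,2\delta_{n+k}],\qquad\alpha=O(\delta_n)
\]
for which the function $f=f_\nu+h$ of Lemma \ref{lem:reduction} solves \eqref{eq:main}. Moreover $\Upsilon(\nu_j)=\Upsilon(\nu_0)+o(\delta_n)$ for $j=1,2$, uniformly in $\nu_0$.
\end{lemma}

\begin{proof}
Let $\nu_1,\nu_2$ range over the stated intervals, and let the real and imaginary parts of $\tilde\alpha=\alpha-\alpha_*(z)$ range over $[-\delta_n,\delta_n]$. On this box $\e\lesssim\delta_n$. By Lemmas \ref{lem:reduction} and \ref{lem:decouple}, it suffices to find a zero of a continuous map of the form
\[
(\nu_1,\nu_2,\tilde\alpha)\mapsto\bigl(\Upsilon(\nu_1)-\Upsilon(\nu_0),\ \Upsilon(\nu_2)-\Upsilon(\nu_0),\ \tilde\alpha\bigr)+o(\delta_n).
\]
From \eqref{eq:mu} we have $0.7<\mu<0.75$, so $\sin(\mu\log2)>0.46$. Hence, for every $m$, the values $\Upsilon(\delta_m/2)$ and $\Upsilon(2\delta_m)$ have opposite signs and modulus greater than $0.23\,\delta_m$. On the other hand $|\Upsilon(\nu_0)|\le0.2\,\delta_{n+k}$. For fixed $k$ and large $n$, each of the four real components of the map therefore has opposite signs on the corresponding pair of faces of the box. The Poincar\'e--Miranda theorem gives a zero.
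\end{proof}

\section{The shape of the water surface}\label{s:shape}

It remains to count the crests and to let $\nu_0\to0$. The definition of $f^\sharp$ also makes sense when some $\nu_j$ vanishes.

\begin{lemma}[Three crests]\label{lem:crests}
There is $\e_0>0$ with the following property. Let $f$ solve \eqref{eq:main}, let $\nu\in[0,\e_0]^3$, and suppose that $|\alpha|\le\e_0$ and $\sup_\T|f-f^\sharp|\le\e_0$. Suppose also that $\theta(\xi_j)=0$ whenever $\nu_j>0$. Then on each interval $(\xi_j,\xi_j+2\pi)$ the function $\theta$ has exactly one zero. It is positive before this zero and negative after it.
\end{lemma}

\begin{proof}
If $\nu_j>0$, Remark \ref{r:reg} bounds $\theta(\xi_j+\nu_j\,\cdot)$ in $C^2[-1,1]$. This function is uniformly close to $\Theta$, and hence close in $C^1$. It vanishes at $0$, and $\Theta'(0)>0$ by Lemma \ref{lem:inner}(2). So for a fixed small $\delta>0$, $\theta$ has the sign of $\xi-\xi_j$ when $0<|\xi-\xi_j|\le\delta\nu_j$. In the same way $\theta$ is $C^1$-close to $\theta_*$ within distance $\delta$ of $\xi_j+\pi$. Since $\theta_*'(\pi)<0$, it has exactly one zero there. On the rest of $\T$, the function $\theta^\sharp$ has the sign of $\sin\xi$ and is bounded away from zero, so the same holds for $\theta$.
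\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $k=1$ and $n$ large in Lemma \ref{lem:match}. For each admissible $\nu_0$ we obtain a solution with
\begin{equation}\label{eq:final}
\sup_\T|f-f^\sharp|\lesssim\delta_n^{1/3},\qquad u\asymp\rho,\qquad u(\xi_j)=P_\alpha(\xi_j)\nu_j,
\end{equation}
and with $\theta(\xi_j)=0$. By Lemmas \ref{lem:conformal} and \ref{lem:crests}, it gives a periodic wave with a negative, real-analytic profile, whose crests correspond exactly to the points $\xi_j$. Their heights are $-\frac12u(\xi_j)^{2/3}$. These are distinct, because $P_\alpha=1+O(\delta_n)$, $\nu_0\le\frac25\nu_2$ and $\nu_2\le4e^{-\pi/\mu}\nu_1<\nu_1/10$. So a minimal period contains three crests.

A reflection preserving the profile would act on the crests modulo the period by $j\mapsto j_0-j$ on $\Z/3\Z$. It would exchange two crests of different heights, which is impossible. Hence the wave is not symmetric.

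Finally, the equivalence class of the wave determines $\nu_0$. The normalization of the period fixes the scale, and the cyclic order of the heights fixes the orientation. There is only one automorphism of the disc sending $\xi_0,\xi_1,\xi_2$ to the three crests, and $P_\alpha$ is its derivative on the boundary. Then $\nu_0=u(\xi_0)/P_\alpha(\xi_0)$. So we have uncountably many inequivalent waves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $k$ and a large $n$, and let $\nu_0\to0$ in Lemma \ref{lem:match}. Along a subsequence $\nu_1,\nu_2$ and $\alpha$ converge. We have $H_0\to0$ in $\cH^2$ and locally uniformly away from $\xi_0$. Since $\|h\|_\cX\lesssim\delta_n^{2/3}$, we may also assume that $h$ converges in the same sense. The limit
\[
f=f_*+H_1+H_2+g+h
\]
solves \eqref{eq:main} and satisfies \eqref{eq:final} with $\nu_0=0$. Also $\theta(\xi_1)=\theta(\xi_2)=0$.

By lower semicontinuity, $d|h'|^2+|h|^2/d$ is integrable near $\xi_0$, so $h\to0$ at $\xi_0$. By the choice of $g$, the function $H_1+H_2+g$ is real at $\xi_0$. Hence $\theta(\xi_0\pm)=\pm\pi/6$. Lemmas \ref{lem:conformal} and \ref{lem:crests} now give a periodic wave with three crests per period. The crest at $\xi_0$ has height $0$ and is a corner of $120^\circ$, and the profile is real analytic elsewhere. The three heights are distinct, so as before the period is minimal and the wave is not symmetric.

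In the limit, Lemma \ref{lem:match} gives $\Upsilon(\nu_1)=o(\delta_n)$ and $\Upsilon(\nu_2)=o(\delta_n)$. The only zero of $\Upsilon$ in $[\delta_m/2,2\delta_m]$ is $\delta_m$. So $\nu_1/\delta_n\to1$ and $\nu_2/\delta_{n+k}\to1$ as $n\to\infty$. This gives the stated heights, and shows that infinitely many of the waves are inequivalent. Lastly, as $n\to\infty$ we have $\alpha\to0$, and $e^{-f/3}\to e^{-f_*/3}$ in $L^1(\T)$ by dominated convergence. Place a corner of each wave at the origin. Then the maps $Z$ of Lemma \ref{lem:conformal}, and with them the profiles, converge locally uniformly.
\end{proof}

\end{document}
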